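\documentclass{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{thmint}{Theorem}
\newtheorem{conjint}[thmint]{Conjecture}

\def\PP{\mathbb{P}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\KK{\mathbb{K}}
\def\fa{\mathfrak{a}}
\def\bM{\mathbf{M}}
\def\bJ{\mathbf{J}}
\def\bL{\mathbf{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\DF}{\operatorname{DF}}
\newcommand{\ord}{\operatorname{ord}}
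\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\red}{\mathrm{red}}

\begin{document}

\title[K-stable deformations without cscS metrics]
{K-stable deformations of Sasakian manifolds without constant scalar curvature metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
C. Tipler and C. van Coevering proved that K-polystability implies the existence of a constant scalar curvature Sasakian structure for small deformations of such a structure, and conjectured that it does so in general. We show that in every odd dimension at least five the implication already fails for large deformations with the same contact form. Five is the least possible dimension. The five dimensional example lies over a smooth projective surface with ample canonical bundle and a K-stable polarization containing no constant scalar curvature K\"ahler metric. Thus the Yau--Tian--Donaldson conjecture, in its original form, fails for surfaces and for manifolds with finite automorphism group.
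\end{abstract}

\maketitle

\section{Introduction}

The Yau--Tian--Donaldson conjecture, as formulated by S. Donaldson~\cite{Don02}, predicts that a polarized manifold $(X,\bL)$ has a constant scalar curvature K\"ahler (cscK) metric in $c_1(\bL)$ exactly when it is K-polystable. It holds for anticanonically polarized Fano manifolds~\cite{CDS15,Tia15}. For general polarizations, existence has been characterized by stronger stability conditions in the work of S. Boucksom and M. Jonsson~\cite{BJ25} and of T. Darvas and K. Zhang~\cite{DZ25}, and by uniform K-stability in the work of A. Trusiani~\cite{Tru26}. On the other hand, J. Liu~\cite{Liu26} has recently given a counterexample to the original statement. It is a fivefold with $\Aut^0(X)=\C^*$.

For a Sasakian manifold $M$ with Reeb vector field $\xi$, the role of $(X,\bL)$ is played by the polarized affine cone $(Y,\xi)$. T. Collins and G. Sz\'ekelyhidi defined K-polystability of such cones~\cite{CS18} and proved that it governs the existence of Sasaki--Einstein metrics~\cite{CS19}. See~\cite{ACL21,JP26} for the approach to extremal structures through weighted K-stability. For constant scalar curvature Sasakian (cscS) structures, C. Tipler and C. van Coevering stated the following.

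\begin{conjint}[\cite{TvC13}]\label{conj}
A polarized cone $(Y,\xi)$ over a compact Sasakian manifold carries a compatible cscS structure if and only if it is K-polystable.
\end{conjint}

Their main theorem is a local case of the existence statement, extending the K\"ahler result of~\cite{Sze10}. Fix a contact manifold $(M,\eta,\xi)$, and write $\cS(\xi,\bar J)$ for the space of Sasakian structures with Reeb field $\xi$ and transverse complex structure $\bar J$. They prove that if a K-polystable Sasakian structure $(\eta,\xi,\Phi)$ is \emph{sufficiently close} to a cscS structure with the same contact form, then its space $\cS(\xi,\bar J)$ contains a cscS structure.

This article determines the dimensions in which the closeness hypothesis can be removed. In dimension three it can: by the uniformization of Sasakian 3-manifolds~\cite[Chapter 10]{BG08}, the Futaki invariant is the only obstruction. In every other dimension it cannot even be weakened to being joined to a cscS structure by a path.

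\begin{thmint}\label{thmint:main}
For every $n\geq 2$ there are a compact regular contact manifold $(M,\eta,\xi)$ of dimension $2n+1$ and a smooth path of Sasakian structures $(\eta,\xi,\Phi_t)$, $0\le t\le 1$, with transverse complex structures $\bar J_t$, such that:
\begin{enumerate}
\item[(i)] every $(M,\eta,\xi,\Phi_t)$ is K-polystable, and the automorphism group of its polarized cone has identity component $\C^*$;
\item[(ii)] $(\eta,\xi,\Phi_1)$ is cscS, and $\cS(\xi,\bar J_t)$ contains a cscS structure for all $t>0$;
\item[(iii)] $\cS(\xi,\bar J_0)$ contains no cscS structure.
\end{enumerate}
In particular Conjecture~\ref{conj} is false in every odd dimension at least five.
\end{thmint}

For comparison, the circle bundle over Liu's fivefold has dimension eleven. The case $n=2$ of Theorem~\ref{thmint:main} comes from the following result.

\begin{thmint}\label{thmint:surface}
There is a smooth projective surface $X$ with $K_X$ ample, and a polarization $L$, such that $(X,L)$ is K-stable but not uniformly K-stable, and $c_1(L)$ contains no cscK metric. It remains K-stable when test configurations are allowed to have real polarizations. It is the central fiber of a smooth polarized family over a disc whose other fibers all admit cscK metrics.
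\end{thmint}

Whether a K-stable manifold without a cscK metric exists was asked by Liu~\cite{Liu26} and by G. Tian and K. Zhang~\cite{TZ26}, who mention an unverified fivefold candidate. M. Hattori~\cite{Hat21} separated K-stability from uniform K-stability for certain log pairs and non-normal surfaces, and conjectured that normal polarized varieties with this property exist. Theorem~\ref{thmint:surface} settles both problems. Tian and Zhang also observed that Liu's example is destabilized by a real polarization on an ordinary test configuration, and suggested allowing these in the definition. The theorem shows that this change does not restore the conjecture.

The idea of making the only destabilizing object irrational is due to V. Apostolov, D. Calderbank, P. Gauduchon and C. T\o nnesen-Friedman~\cite{ACGT08}, and it also underlies~\cite{Liu26}. Both papers use the Calabi ansatz. We use instead negative curves of high genus, whose effect on slope stability was found by J. Ross~\cite{Ros06} and by D. Panov and Ross~\cite{PR09}. The latter paper reduces slope stability of surfaces to divisors. We make a similar reduction for arbitrary test configurations, bounding the Donaldson--Futaki invariant from below by a functional of a convex path of divisors, a divisorial form of the test curves of~\cite{RWN14}. We then construct a configuration of curves for which this functional is non-negative, and vanishes only when two of the curves degenerate at speeds in the ratio $\sqrt[3]{2}$.

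The higher dimensions are reached by a product theorem. For Fano varieties product theorems are due to Z. Zhuang~\cite{Zhu20}.

\begin{thmint}\label{thmint:product}
The product of a K-stable polarized manifold with a polarized elliptic curve is K-stable.
\end{thmint}

Theorem~\ref{thmint:product}, and hence the case $n\ge3$ of Theorem~\ref{thmint:main}, uses the approximation theorem in Trusiani's preprint~\cite{Tru26}. The proofs of Theorem~\ref{thmint:surface} and of the case $n=2$ use only published results. None of our proofs depends on~\cite{Liu26}.

Section~\ref{sec:stab} contains the general estimates and the proof of Theorem~\ref{thmint:product}. The examples are constructed in the final section.

\section{Background on Sasakian manifolds and K-stability}

\subsection{Regular Sasakian structures}

We refer to~\cite{BG08} for Sasakian geometry, and only need the regular case. Let $\bL$ be an ample line bundle on a projective manifold $X$, with a Hermitian metric of positive curvature. The unit circle bundle $M\subset\bL^{-1}$ has a Sasakian structure $(\eta,\xi,\Phi)$. Here $\eta$ is the connection form, $\xi$ generates the circle action, and $\Phi$ is the horizontal lift of the complex structure of $X$. Its cone is
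\[ Y=\operatorname{Spec}\bigoplus_{k\geq0}H^0(X,\bL^k). \]
Up to a fixed constant, the transverse K\"ahler forms of the structures in $\cS(\xi,\bar J)$ are the K\"ahler forms in $c_1(\bL)$. So $\cS(\xi,\bar J)$ contains a cscS structure if and only if $c_1(\bL)$ contains a cscK metric.

\begin{lem}\label{lem:gray}
Let $(X_t,\bL_t)$, $0\le t\le1$, be a smooth family of polarized manifolds, and suppose that $c_1(\bL_1)$ contains a cscK metric. Then their cones are those of a smooth path of Sasakian structures $\Phi_t$ on a fixed contact manifold $(M,\eta,\xi)$, with $\Phi_1$ cscS.
\end{lem}

\begin{proof}
Choose a smooth family of positively curved Hermitian metrics whose curvature at $t=1$ is cscK, and trivialize the family of circle bundles equivariantly. This gives contact forms $\eta_t$ on one manifold with the same Reeb field, so $\dot\eta_t$ is basic. Define $V_t\in\ker\eta_t$ by $d\eta_t(V_t,\cdot)=-\dot\eta_t$. The flow of $V_t$ pulls $\eta_t$ back to $\eta_0$.
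\end{proof}

\subsection{Test configurations and flag ideals}

The following material can be found in~\cite{BHJ17}. Let $X$ be a projective manifold of dimension $n$, let $L$ be an ample $\Q$-line bundle, and put $\bar S=-nK_X\cdot L^{n-1}/L^n$. We often omit pullbacks from the notation.

A test configuration $(\cX,\cL)$ is always normal and compactified over $\PP^1$, and $\cL$ is a relatively semiample $\Q$-line bundle. Two test configurations are \emph{equivalent} if their polarizations differ on a common model by a multiple of the central fiber. Those equivalent to $(X\times\PP^1,L)$ are \emph{trivial}. Put
\[ \bM(\cX,\cL)=K^{\log}_{\cX/\PP^1}\cdot\cL^n+\frac{\bar S}{n+1}\cL^{n+1},
\qquad K^{\log}_{\cX/\PP^1}=K_{\cX/\PP^1}+\cX_{0,\red}-\cX_0. \]
This is $L^n$ times the non-Archimedean Mabuchi functional, and it depends only on the equivalence class. The Donaldson--Futaki invariant is given by
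\[ L^n\,\DF(\cX,\cL)=\bM(\cX,\cL)+(\cX_0-\cX_{0,\red})\cdot\cL^n\ \geq\ \bM(\cX,\cL). \]
A normalized base change of degree $d$ multiplies $\bM$ by $d$, and for suitable $d$ it makes the central fiber reduced. So stability may be defined with either invariant.

Let $\varpi$ be the coordinate on $\C\subset\PP^1$. A \emph{flag ideal} of exponent $p$ is an ideal
\[ \fa=\sum_{j\ge0}\fa_j\varpi^j,\qquad 0\neq\fa_0\subset\fa_1\subset\cdots\subset\cO_X, \]
such that $\fa_j=\cO_X$ for large $j$, $pL$ is a line bundle, and each $pL\otimes\fa_j$ is globally generated. Let $\rho:\cX\to X\times\PP^1$ be its normalized blow-up and write $\fa\cO_\cX=\cO_\cX(-p\cD)$. Then $(\cX,\cL=L-\cD)$ is a test configuration, and every test configuration is equivalent to one of this form~\cite{Oda13,BHJ17}. In this form we put
\[ \bJ(\cX,\cL)=-\frac{\cL^{n+1}}{n+1}. \]
This is $L^n$ times the non-Archimedean $J$-functional. It is positive unless the test configuration is trivial, that is, unless $\fa$ is the unit ideal.

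\begin{defn}
The pair $(X,L)$ is \emph{K-semistable} if $\bM\geq0$ for all test configurations, and \emph{K-stable} if $\bM>0$ for all non-trivial ones. It is \emph{uniformly K-stable} if $\bM\geq\delta\bJ$ for some $\delta>0$.
\end{defn}

A \emph{real polarization} of $\cX$ is a finite convex combination, with real coefficients, of polarizations $\cL$ as above. This includes the relatively ample real classes restricting to $L$. The formula for $\bM$ still applies.

We need two analytic results.

\begin{thm}\label{thm:analytic}
Let $(X,L)$ be a polarized manifold.
\begin{enumerate}
\item[(i)] If $\Aut^0(X)$ is compact and $c_1(L)$ contains a cscK metric, then $(X,L)$ is uniformly K-stable.
\item[(ii)] If $X$ is a surface, $K_X\cdot L=L^2$, and both $K_X$ and $2L-K_X$ are ample, then $c_1(L)$ contains a cscK metric.
\end{enumerate}
\end{thm}

In (i) the K-energy is coercive by~\cite[Theorem 1.5]{BDL20}, and one takes slopes using~\cite{BHJ19}. In (ii) the K-energy is proper by~\cite{SW08}, and the metric exists by~\cite{CC21}.

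\subsection{K-stability of the cone}

The cone $(Y,\xi)$ is K-polystable if, for every torus whose Lie algebra contains $\xi$, every equivariant test configuration has non-negative Donaldson--Futaki invariant in the sense of~\cite{CS18}, with equality only for products. Our sign is opposite to that of~\cite{TvC13}. As is standard since~\cite{LX14}, total spaces are taken to be normal. Without a convention of this kind, even the round sphere would violate the equality clause.

\begin{lem}\label{lem:cone}
If $(X,\bL)$ is K-stable, then its cone $(Y,\xi)$ is K-polystable.
\end{lem}

\begin{proof}
A test configuration $\cY$ of the cone is equivariant for the $\C^*$ generated by $\xi$. So $\cY=\operatorname{Spec}\bigoplus_k\mathcal R_k$ for a normal graded $\C[\varpi]$-algebra. By~\cite{Dem88}, its $\operatorname{Proj}$ is a test configuration $(\cX,\cL)$ of $(X,\bL)$ for which $\mathcal R_k$ is the space of sections of $\lfloor k\cL\rfloor$ over $\C$. Here $\cL$ is a relatively ample $\Q$-divisor whose fractional part is supported on $\cX_0$. By Riemann--Roch, the total weight on $\mathcal R_k/\varpi\mathcal R_k$ is
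\[ \frac{k^{n+1}}{(n+1)!}\cL^{n+1}-\frac{k^n}{2\,n!}\bigl(K_{\cX/\PP^1}+2\{k\cL\}\bigr)\cdot\cL^n+O(k^{n-1}). \]
The invariant of~\cite{CS18} is read off from the leading polar terms of the index and weight characters, which see only the mean of the periodic coefficient. It is therefore a positive multiple of
\[ \bL^n\,\DF(\cX,\cL)+2\operatorname{mean}_k\bigl(\{k\cL\}\cdot\cL^n\bigr). \]
Both terms are non-negative. If both vanish, then $(\cX,\cL)=(X\times\PP^1,\bL+c\cX_0)$ with $c\in\Z$, so $\cY$ is a product.
\end{proof}

\section{Curves, products and stability}\label{sec:stab}

Integrals with no indicated domain are over $s\in[0,\infty)$.

\subsection{Reduction to paths of divisors}

In this subsection $X$ is a smooth projective surface and $L$ is an ample $\Q$-divisor with $K_X\cdot L=L^2$, so that $\bar S=-2$. We fix a reduced simple normal crossing divisor $C=C_1+\cdots+C_r$.

\begin{defn}
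An \emph{admissible path} is a finite sum $D_s=\sum_\Gamma x_\Gamma(s)\Gamma$, $s\geq0$, over irreducible curves, such that $L-D_s$ is nef for all $s$, and each $x_\Gamma$ is continuous, convex, piecewise affine, non-negative and compactly supported. Writing $\{x_{C_i}>0\}=[0,T_i)$, we put
\[ \cE(D)=\int\bigl((2L-K_X)\cdot D_s-D_s^2\bigr)ds+\sum_{i=1}^r\int_0^{T_i}(L-D_s)\cdot C_i\,ds. \]
\end{defn}

A flag ideal $\fa$ of exponent $p$ determines an admissible path. Let $x_\Gamma$ be the greatest convex function with $x_\Gamma(j/p)\leq\ord_\Gamma(\fa_j)/p$ for all $j$. Its epigraph is $1/p$ times the Newton polygon of $\fa$ along $\Gamma\times\{0\}$, so \emph{its slopes are rational}. Let $\fa_{k,j}$ be the coefficient of $\varpi^j$ in $\fa^k$. Then
\begin{equation}\label{eq:ord}
0\leq\ord_\Gamma(\fa_{k,j})-kp\,x_\Gamma(j/kp)\leq c
\end{equation}
with $c$ independent of $k$ and $j$. The lower bound is convexity. The upper bound follows by multiplying powers of the ideals at two consecutive vertices of the polygon. Since $kpL\otimes\fa_{k,j}$ is globally generated, $kpL-\sum\ord_\Gamma(\fa_{k,j})\Gamma$ has no fixed curve and is nef. Hence $L-D_s$ is nef.

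\begin{prop}\label{prop:reduction}
Let $(\cX,\cL)$ be given by a flag ideal with path $D$. Then
\[ \bM(\cX,\cL)\geq2\,\cE(D). \]
If $D\equiv0$, then $\bM(\cX,\cL)\geq2\,\bJ(\cX,\cL)$.
\end{prop}

\begin{proof}
For a subvariety $V\subset X$ of dimension $d$, let $\tilde V\subset\cX$ be the strict transform of $V\times\PP^1$. Asymptotic Riemann--Roch on the blow-up of $V\times\PP^1$ gives (cf.~\cite[Proposition 2.6]{Mum77})
\begin{equation}\label{eq:mumford}
\tilde V\cdot\cL^{d+1}=\lim_{k\to\infty}\frac{(d+1)!}{(kp)^{d+1}}\sum_{j\geq0}
\Bigl(h^0(V,kpL\otimes\fa_{k,j}\cO_V)-h^0(V,kpL)\Bigr).
\end{equation}
The sum has $O(k)$ non-zero terms. If $V$ is a smooth curve and $\fa_{k,j}\cO_V\neq0$, the $j$-th term is minus the colength of this ideal, up to a bounded error. We apply (\ref{eq:mumford}) three times.

First let $V=G$ be a general very ample curve. Then $\tilde G=\rho^*G$, and the colength is $\sum\ord_\Gamma(\fa_{k,j})\,\Gamma\cdot G$. By (\ref{eq:ord}),
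\begin{equation}\label{eq:A}
\rho^*G\cdot\cL^2=-2\int G\cdot D_s\,ds.
\end{equation}
By linearity this holds for every divisor $G$ on $X$.

Next let $V=C_i$. The ideal $\fa_{k,j}\cO_{C_i}$ is zero for $j<kpT_i$. For the other $j$ it is non-zero, of colength at least $kp\,D_{j/kp}\cdot C_i$. So
\[ \tilde C_i\cdot\cL^2\leq-2T_i\,L\cdot C_i-2\int_{T_i}^\infty D_s\cdot C_i\,ds, \]
and with (\ref{eq:A}) we get
\begin{equation}\label{eq:B}
(\rho^*C_i-\tilde C_i)\cdot\cL^2\geq2\int_0^{T_i}(L-D_s)\cdot C_i\,ds.
\end{equation}

Finally let $V=X$. Sections of $kpL\otimes\fa_{k,j}$ vanish along $kpD_{j/kp}$, and $\vol(L-D_s)=(L-D_s)^2$. Fatou's lemma gives
\begin{equation}\label{eq:C}
\bJ(\cX,\cL)=-\tfrac13\cL^3\geq\int\bigl(2L\cdot D_s-D_s^2\bigr)ds.
\end{equation}

The pair $(X\times\PP^1,\,C\times\PP^1+X\times\{0\})$ is log canonical. Therefore
\[ K^{\log}_{\cX/\PP^1}=\rho^*K_X+\sum_i(\rho^*C_i-\tilde C_i)+R, \]
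where $R\geq0$ is supported on $\cX_0$ and has the log discrepancies of this pair as its coefficients. As $R\cdot\cL^2\geq0$, (\ref{eq:A}) and (\ref{eq:B}) give
\[ \bM\geq-2\int K_X\cdot D_s\,ds+2\sum_i\int_0^{T_i}(L-D_s)\cdot C_i\,ds+2\bJ. \]
This proves the second assertion, and the first follows from (\ref{eq:C}).
\end{proof}

\begin{lem}\label{lem:equality}
Let $T_1,\dots,T_r$ be positive rational numbers, put $D_s=\sum_i(1-s/T_i)_+C_i$, and suppose that $L-D_s$ is ample for all $s$. Then there is a test configuration with
\[ \bM=2\,\cE(D),\qquad\bJ\geq\int L\cdot D_s\,ds. \]
\end{lem}

\begin{proof}
Choose $p$ so that $pL$, all $pT_i$ and all $pD_{T_i}$ are integral, and put $\fa_j=\cO_X(-\lceil pD_{j/p}\rceil)$. The classes $L-D_s$ form a compact subset of the ample cone. So for large $p$ this is a flag ideal, and its path is $D$.

The ideal is locally monomial in equations of $C\times\PP^1+X\times\{0\}$. Its normalized blow-up is thus toroidal, and $R=0$. Multiplying powers of the ideals at consecutive break points of $D$ shows that
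\[ \cO_X(-kpD_{s'})\subset\fa_{k,j}\subset\cO_X(-\lceil kpD_{j/kp}\rceil), \]
where $s'=j/kp+O(1/k)$ lies in the same interval of linearity as $j/kp$, and $kpD_{s'}$ is integral. Hence (\ref{eq:B}) and (\ref{eq:C}) are equalities. The bound for $\bJ$ follows from $(L-D_s)\cdot D_s\geq0$.
\end{proof}

\subsection{Construction of the intersection matrix}\label{subsec:matrix}

We want $\cE$ to have a critical point at which the ratios of the $T_i$ are irrational, although all intersection numbers are rational. The next lemma makes this possible.

\begin{lem}\label{lem:arith}
Put $\tau_i=2^{-i/3}$ for $i=1,2,3$. There are $r>3$, real numbers $\tau_4,\dots,\tau_r\in(0,\tau_3)$, and positive integers $N_{ij}$ for $i\leq3<j\leq r$, such that with $\theta_{ij}=\tau_j/\tau_i$ the numbers
\[ \sum_{j>3}N_{ij}\theta_{ij},\quad\sum_{j>3}N_{ij}\theta_{ij}^2\quad(i\leq3),
\qquad\qquad\sum_{i\leq3}N_{ij}\theta_{ij}\quad(j>3) \]
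are all rational.
\end{lem}

\begin{proof}
Let $\alpha=\sqrt[3]2$ and $\KK=\Q(\alpha)\subset\R$. For $\nu\in\Z^3_{>0}$ and $e\in\{1,2\}$ put
\[ \lambda(\nu)=\sum_{i=1}^3\nu_i\alpha^i,\qquad
v_e(\nu)=\Bigl(\nu_i\bigl(\alpha^i/\lambda(\nu)\bigr)^e\Bigr)_{i=1,2,3}\in(\KK/\Q)^3. \]
Fix $e$. We claim that a real linear functional on $(\KK/\Q)^3\otimes_\Q\R$ which is non-negative on all $v_e(\nu)$ vanishes on all of them.

Let $\omega=\exp(2\pi\sqrt{-1}/3)$, and let $\sigma:\KK\to\C$ be the embedding with $\sigma(\alpha)=\omega\alpha$. The map $\sigma-\mathrm{id}$ induces an isomorphism $(\KK/\Q)\otimes\R\cong\C$. Put
\[ p_i=\nu_i\alpha^i/\lambda(\nu),\qquad\zeta=\sum_ip_i\omega^i=\sigma(\lambda(\nu))/\lambda(\nu)\neq0. \]
The $p_i$ are barycentric coordinates of $\zeta$. As $\nu$ varies, $\zeta$ runs over a dense subset of the triangle with vertices $1,\omega,\omega^2$. The value of a functional on $v_e(\nu)$ has the form $\lambda(\nu)^{1-e}f(\zeta)$, where
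\[ f(\zeta)=\re\sum_i\gamma_i\,p_i\bigl(\omega^{ie}\zeta^{-e}-1\bigr) \]
for constants $\gamma_i\in\C$. Write $\gamma_i\omega^{ie}=a+b\omega^i+c\omega^{-i}$. Then
\[ f(\zeta)=\begin{cases}
\re\bigl[a(\zeta^{-1}-\bar\zeta)+c(\bar\zeta\zeta^{-1}-\zeta)\bigr],&e=1,\\[2pt]
\re\bigl[a(\zeta^{-2}-\zeta)+b(\zeta^{-1}-\bar\zeta)+c(\bar\zeta\zeta^{-2}-1)\bigr],&e=2.
\end{cases} \]
By continuity $f\geq0$ on each circle $|\zeta|=\epsilon$ with $0<\epsilon<\frac12$.

If $e=1$, the mean of $f$ on these circles is zero. So $f$ vanishes on them, and hence on $\C^*$ by analyticity. If $e=2$, the mean is $-\re c$, and it bounds the modulus of every Fourier coefficient of $f$. The coefficients of frequencies $2$, $3$ and $1$ have moduli $|a|/2\epsilon^2$, $|c|/2\epsilon$ and $|b|/2\epsilon+O(\epsilon)$. Letting $\epsilon\to0$ gives $a=b=c=0$. This proves the claim.

It follows that the convex cone generated by the $v_e(\nu)$ is a linear subspace. Choose finitely many vectors $\nu^4,\dots,\nu^r$ which generate this cone for both values of $e$. Then $-\sum_jv_e(\nu^j)$ is a non-negative combination of the $v_e(\nu^j)$. So there are relations
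\[ \sum_{j>3}w_{e,j}\,v_e(\nu^j)=0,\qquad w_{e,j}>0,\qquad e=1,2. \]
These are rational linear equations, so we may take $w_{e,j}\in\Q$. Put
\[ q_j=\epsilon\,\frac{w_{2,j}}{w_{1,j}},\qquad k_j=\kappa\,\frac{w_{1,j}^2}{w_{2,j}},\qquad
\tau_j=\frac{q_j}{\lambda(\nu^j)},\qquad N_{ij}=k_j\nu^j_i. \]
Here $\epsilon>0$ is rational and so small that all $\tau_j<\tau_3$, and $\kappa$ is a positive integer making all $k_j$ integral. Then $\sum_iN_{ij}\theta_{ij}=k_jq_j$ is rational. Since $k_jq_j^e=\kappa\epsilon^ew_{e,j}$, the class of $\sum_jN_{ij}\theta_{ij}^e$ in $\KK/\Q$ is the $i$-th component of $\kappa\epsilon^e\sum_jw_{e,j}v_e(\nu^j)=0$.
\end{proof}

We fix these data, and extend $N$ to a symmetric $r\times r$ matrix whose remaining entries are zero. Define, for $i\leq3<j$,
\begin{equation}\label{eq:lb}
\begin{aligned}
l_i'&=\sum_{j>3}N_{ij}\bigl(\tfrac53\theta_{ij}^2-2\theta_{ij}\bigr),&
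b_i'&=\sum_{j>3}N_{ij}\bigl(4\theta_{ij}-\tfrac53\theta_{ij}^2\bigr),\\
l_j'&=\sum_{i\le3}N_{ij}\bigl(1-\tfrac43\theta_{ij}\bigr),&
b_j'&=\sum_{i\le3}N_{ij}\bigl(3-\tfrac23\theta_{ij}\bigr).
\end{aligned}
\end{equation}
These numbers are rational by the lemma. After multiplying $N$ by a positive integer, we may assume that they are integers.

\subsection{The model functional}

For $T\in[0,\infty)^r$ let $\chi_i$ be the indicator function of $[0,T_i)$, and let $e_i(s)=(1-s/T_i)_+$. Put
\begin{gather*}
\Psi(T)=\sum_i\bigl(l_i'+\tfrac12b_i'\bigr)T_i-5\sum_{i<j}N_{ij}\int e_ie_j,\\
\psi_i=b_i'-\sum_jN_{ij}(\chi_j+2e_j),\qquad\gamma_i(T)=\frac1{T_i}\int\psi_ie_i.
\end{gather*}
If $T_i=0$ we set $e_i=0$ and $\gamma_i=0$. Both $\psi_i$ and $\gamma_i$ are bounded independently of $T$.

\begin{lem}\label{lem:Psi}
The continuous function $\Psi$ is non-negative and vanishes exactly on the ray $\R_{\geq0}\tau$. There is a constant $c_0$ such that $T_i\gamma_i(T)^2\leq c_0\Psi(T)$ for all $T$ and $i$.
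\end{lem}

\begin{proof}
For $T_i>0$ we have $\int e_ie_j=T_i\,\phi(T_j/T_i)$, where
\[ \phi(\theta)=\tfrac16(3\theta-\theta^2)\quad(\theta\leq1),\qquad
\phi(\theta)=\tfrac16(3-\theta^{-1})\quad(\theta\geq1). \]
This function is $C^2$, with $\phi'>0$ and $\phi''<0$. By (\ref{eq:lb}),
\[ \Psi(T)=5\sum_{i\leq3<j}N_{ij}\Bigl(T_i\phi(\theta_{ij})+\phi'(\theta_{ij})(T_j-\theta_{ij}T_i)-T_i\phi(T_j/T_i)\Bigr), \]
where the last term in the bracket is read as $0$ if $T_i=0$. By strict concavity each bracket is non-negative, and it vanishes only when $T_j=\theta_{ij}T_i$. This gives the first assertion.

Let $\hat\tau$ be the point of the ray on the simplex $\sum T_i=1$. Since $\phi''<0$, the Hessian of $\Psi$ on the simplex is positive definite at $\hat\tau$. By compactness $\Psi(T)\geq c^{-1}|T-\hat\tau|^2$ on the simplex, for some $c>0$.

If $0<T_j\leq T_i$ and $\theta=T_j/T_i$, then
\[ \frac2{T_i}\int(\chi_j+2e_j)e_i=4\theta-\tfrac53\theta^2,\qquad
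\frac2{T_j}\int(\chi_i+2e_i)e_j=3-\tfrac23\theta. \]
So each $\gamma_i$ is smooth near $\hat\tau$, and it vanishes at $\hat\tau$ by (\ref{eq:lb}). Being bounded, it is $O(|T-\hat\tau|)$ on the simplex. The inequality follows there, and then everywhere because both sides are homogeneous of degree one.
\end{proof}

For a positive integer $m$ put
\[ l_i=\tfrac13m+l_i',\qquad b_i=-\tfrac73m+b_i',\qquad q(v)=m\sum_iv_i^2-\sum_{i,j}N_{ij}v_iv_j. \]
Let $x_i\geq0$ be continuous, convex, piecewise affine functions on $[0,\infty)$ which vanish on $[T_i,\infty)$. Let $z_i$ be arbitrary continuous functions with compact support. Define
\[ \cF(T,x,z)=\int\Bigl[\sum_i\chi_i\Bigl(l_i+mx_i-\sum_jN_{ij}x_j\Bigr)+\sum_ib_ix_i+q(x-z)\Bigr]ds. \]
For $z=0$ this is the value of $\cE$ on the path $\sum x_iC_i$ when $C_i^2=-m$, $C_i\cdot C_j=N_{ij}$, $L\cdot C_i=l_i$ and $(2L-K_X)\cdot C_i=b_i$. The variable $z$ will account for the other curves on the surface.

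\begin{prop}\label{prop:model}
We have $\cF(T,e,0)=\Psi(T)$. For each sufficiently large $m$ there is a constant $c_m$ such that, for all $T,x,z$ as above,
\[ \cF(T,x,z)\geq\tfrac12\Psi(T)+\sum_i\|x_i-e_i-z_i\|_{L^2}^2-c_m\sum_i\|z_i\|_{L^1}. \]
\end{prop}

\begin{proof}
In $\cF(T,e,0)$ the coefficient of $mT_i$ is $\frac13+\frac12-\frac76+\frac13=0$. The remaining terms give $\Psi(T)$, because $\int(\chi_ie_j+\chi_je_i)=3\int e_ie_j$.

Put $y=x-e$ and $w=y-z$, and let $q(\cdot,\cdot)$ be the bilinear form of $q$. Since $y_i$ is supported in $[0,T_i]$, expanding $q(e+w)$ gives
\begin{equation}\label{eq:expand}
\cF=\Psi(T)+m\sum_iR_i+\sum_i\int\psi_iy_i+\int q(w)-2\int q(e,z),
\end{equation}
where $R_i=\int(2e_i-\frac43)y_i$. The last term is bounded in absolute value by a constant, depending on $m$, times $\sum\|z_i\|_{L^1}$. In the rest of the proof $c$ denotes constants independent of $m,T,x,z$.

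Fix $i$ with $T_i>0$. By convexity $x_i(s)=\int(u-s)_+\,d\mu(u)$ for a positive measure $\mu$ on $(0,T_i]$. As $\int(2e_i-\frac43)e_i=0$, we find
\[ R_i=\int(2e_i-\tfrac43)x_i=\frac13\int u^2\Bigl(1-\frac u{T_i}\Bigr)d\mu(u)\geq0. \]
The function $(u-s)_+-\frac{u^2}{T_i^2}(T_i-s)_+$ is the difference of the two non-negative functions
\[ \Bigl(1-\frac{u^2}{T_i^2}\Bigr)(u-s)_+\quad\text{and}\quad\frac{u^2}{T_i^2}\bigl((T_i-s)_+-(u-s)_+\bigr). \]
Each has integral $\frac12u^2(1-u^2/T_i^2)\leq u^2(1-u/T_i)$. Integrating against $\mu$, we can write
\[ y_i=a_ie_i+f_i,\qquad a_i\in\R,\qquad\int f_i=0,\qquad\|f_i\|_{L^1}\leq6R_i. \]
Then $\int y_i=a_iT_i/2$, and so $\int\psi_iy_i=2\gamma_i\int y_i+\int\psi_if_i$. Also
\[ \Bigl|\int y_i\Bigr|=\Bigl|\int_0^{T_i}(w_i+z_i)\Bigr|\leq\sqrt{T_i}\,\|w_i\|_{L^2}+\|z_i\|_{L^1}. \]
By Lemma~\ref{lem:Psi},
\begin{align*}
\Bigl|\int\psi_iy_i\Bigr|&\leq2\sqrt{c_0\Psi(T)}\,\|w_i\|_{L^2}+c\|z_i\|_{L^1}+cR_i\\
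&\leq\frac{\Psi(T)}{2r}+2rc_0\|w_i\|_{L^2}^2+c\|z_i\|_{L^1}+cR_i.
\end{align*}
Insert this in (\ref{eq:expand}) and use $q(w)\geq(m-c)\sum w_i^2$. For large $m$ the result follows.
\end{proof}

\subsection{Products and K-stability}

Here $X$ has any dimension. If $Z$ is a smooth projective curve, $F$ denotes the class of a fiber of $X\times Z\to Z$.

We use the positive intersection product $\langle\cdot\rangle$ of~\cite{BFJ09}. On the big cone of a projective variety of dimension $n+1$ the volume is $C^1$. Its derivative at $\cL$ is $(n+1)\langle\cL^n\rangle$, and $\langle\cL^n\rangle=\cL^n$ if $\cL$ is nef. For a general very ample divisor $H$, the number $\langle\cL^n\rangle\cdot H$ is the restricted volume of $\cL$ on $H$, so it is at most $\vol(\cL|_H)$.

\begin{thm}[\cite{Li22,Li23,Tru26}]\label{thm:models}
Let $(X,L)$ be a K-semistable polarized manifold of dimension $n$.
\begin{enumerate}
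\item[(i)] The K-energy has non-negative slope along every finite energy geodesic ray.
\item[(ii)] Let $\cW\to X\times\PP^1$ be a smooth test configuration with $\cW_{0,\red}$ simple normal crossing. Let $\cL=L+\cD$, where $\cD\geq\cW_0$ is any $\Q$-divisor supported on $\cW_0$. Then
\[ \langle\cL^n\rangle\cdot\Bigl(K^{\log}_{\cW/\PP^1}+\frac{\bar S}{n+1}\cL\Bigr)\geq0. \]
\end{enumerate}
\end{thm}

Indeed, by~\cite[Theorem B and Corollary A]{Tru26} the non-Archimedean Mabuchi functional is non-negative on all metrics of finite energy. Then (i) follows from~\cite{Li22}, as recorded in~\cite[Corollary 2.3]{TZ26}, and (ii) follows from the formula of~\cite{Li23} for this functional on a big model.

The proof of the next lemma is analogous to an argument used in the Fano case in~\cite{Zho20}.

\begin{lem}\label{lem:semiprod}
If $(X,L)$ is K-semistable, then so is $(X\times Z,L+aF)$, for every curve $Z$ and every rational $a>0$.
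\end{lem}

\begin{proof}
Fix a K\"ahler form $\chi\in c_1(L)$. X. Chen and J. Cheng~\cite{CC18,CC21} proved that the conclusion of Theorem~\ref{thm:models}(i) implies the following: for every $\epsilon>0$ there is $\omega_\epsilon\in c_1(L)$ with $S(\omega_\epsilon)-\epsilon\operatorname{tr}_{\omega_\epsilon}\chi$ constant. The product of $\omega_\epsilon$ with a constant curvature metric on $Z$ solves the same equation on $X\times Z$, where $\chi$ is now semipositive. By convexity~\cite{BB17} it minimizes the K-energy twisted by $\epsilon\chi$. Taking slopes~\cite{BHJ19} along a given test configuration yields $\bM+\epsilon c\geq0$, where $c$ is an intersection number independent of $\epsilon$. Let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmint:product}]
Let $(X,L)$ be K-stable of dimension $n-1$, and let $Z$ be an elliptic curve. The constant $\bar S$ of $(X\times Z,L+aF)$ equals that of $(X,L)$ for every $a>0$. By Lemma~\ref{lem:semiprod}, it remains to show that a test configuration $(\cY,\cL)$ of the product with $\bM=0$ is trivial. Passing to the ample model and adding a large multiple of $\cY_0$, we may assume that $\cL$ is ample.

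\emph{Step 1. The restriction to a general fiber $X\times\{z\}$ is trivial.}
Following~\cite{LX14}, after a base change we may assume that $\cY$ has an equivariant semistable resolution. Let $\cY'$ be its relative canonical model over $\cY$~\cite{BCHM10}. It has canonical singularities and reduced central fiber. Put $\cK=K_{\cY'/\PP^1}$. Then $\cH=\cK+b\cL$ is ample for large $b$. Since $\cY'$ is klt and $Z$ contains no rational curve, the rational map $\cY'\dashrightarrow Z$ is a morphism~\cite{HM07}. So $F$ is defined on $\cY'$.

For small rational $\epsilon>0$ put $\cL_\epsilon=\cL-\epsilon F$. This class is big but need not be nef. Apply Theorem~\ref{thm:models}(ii) to the K-semistable manifold $(X\times Z,L+(a-\epsilon)F)$, on a resolution of $\cY'$ dominating the product. Divisors exceptional over $\cY'$ are orthogonal to $\langle\cL_\epsilon^n\rangle$, since adding them does not change the volume. With $\sigma=\bar S/(n+1)$ we get
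\[ 0\leq\langle\cL_\epsilon^n\rangle\cdot(\cK+\sigma\cL_\epsilon)
=\langle\cL_\epsilon^n\rangle\cdot\bigl(\cH+(\sigma-b)\cL_\epsilon-b\epsilon F\bigr). \]
Let $H$ be a general member of a very ample multiple of $\cH$. The class $\cL$ is nef and big on both $\cY'$ and $H$. Differentiability of the volume on these two varieties gives
\begin{gather*}
\langle\cL_\epsilon^n\rangle\cdot\cL_\epsilon=\vol(\cL_\epsilon)=\cL_\epsilon^{n+1}+o(\epsilon),\qquad
\langle\cL_\epsilon^n\rangle\cdot F=\cL_\epsilon^n\cdot F+o(1),\\
\langle\cL_\epsilon^n\rangle\cdot H\leq\vol(\cL_\epsilon|_H)=\cL_\epsilon^n\cdot H+o(\epsilon).
\end{gather*}
Therefore
\[ 0\leq\cL_\epsilon^n\cdot(\cK+\sigma\cL_\epsilon)+o(\epsilon)
=\bM(\cY,\cL)-n\epsilon\,F\cdot\Bigl(\cK\cdot\cL^{n-1}+\frac{\bar S}n\cL^n\Bigr)+o(\epsilon). \]
A general fiber $\cY'_z$ is a normal test configuration of $(X,L)$ with reduced central fiber. By adjunction the right hand side is $-n\epsilon\,\bM(\cY'_z,\cL)+o(\epsilon)$. So $\bM(\cY_z',\cL)\leq0$, and $(\cY'_z,\cL)$ is trivial by the K-stability of $X$.

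\emph{Step 2. Comparison with $X\times\PP^1$.}
Replace $(\cY,\cL)$ by an equivalent test configuration given by a flag ideal $\fa$ of exponent $p$, so that $\cL=L+aF-\cD$. By Step 1, $\fa$ restricts to the unit ideal over a general $z$. Its zero scheme therefore lies over a finite set $\Sigma\subset Z$.

Choose a finite morphism $Z\to Z'=\PP^1$ which is \'etale at the points of $\Sigma$ and injective on $\Sigma$. It maps this zero scheme isomorphically onto the zero scheme of an ideal $\fa'$ on $X\times Z'\times\C$, whose pullback agrees with $\fa$ near $\Sigma$. By flat base change the sheaves $pL\otimes\fa'_j$ are globally generated relative to $Z'$. So for large $a'$, the ideal $\fa'$ is a flag ideal for $(X\times Z',L+a'F)$. Let $\bM'$ be its invariant.

On either blow-up, $\cD$ and the exceptional divisors are disjoint from a general fiber $F$, and $\dim X=n-1$. So every term of $K^{\log}\cdot\cL^n$ or $\cL^{n+1}$ which contains $F$ or the canonical class of the curve vanishes. So do the terms containing only classes from $X$. The remaining terms are supported over the zero scheme, and they are the same for $\fa$ and $\fa'$ because normalized blow-ups commute with \'etale base change. Only the constant $\bar S$ differs, being $\bar S+2/a'$ on $X\times Z'$. By Lemma~\ref{lem:semiprod},
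\[ 0\leq\bM'=\bM(\cY,\cL)-\frac2{a'}\bJ(\cY,\cL)=-\frac2{a'}\bJ(\cY,\cL). \]
Hence $\bJ(\cY,\cL)=0$, and the test configuration is trivial.
\end{proof}

\section{Examples}

\subsection{A family of double covers}\label{subsec:surfaces}

We realize twice the numerical data of Proposition~\ref{prop:model} on a double cover of a rational surface. There are two large parameters. First $m$ is chosen, and then $k$.

Take $r$ general plane curves of a degree $d$ with $d^2\geq\max N_{ij}$. For each $i<j$, blow up $d^2-N_{ij}$ of the intersection points of the $i$-th and $j$-th curves. We obtain a surface $\bar P$ with a simple normal crossing divisor $\sum\bar\Gamma_i$ such that $\bar\Gamma_i\cdot\bar\Gamma_j=N_{ij}$ for $i\neq j$. Fix a very ample divisor $\bar A$ on $\bar P$.

Let $m$ be a large multiple of $3$. On each $\bar\Gamma_i$ blow up $\bar\Gamma_i^2+m$ distinct points which lie on no other $\bar\Gamma_j$. Call the resulting surface $P_0$. The strict transforms satisfy
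\[ \Gamma_i^2=-m,\qquad\Gamma_i\cdot\Gamma_j=N_{ij}\quad(i\neq j). \]
Let $E$ be the sum of all exceptional curves of $P_0\to\bar P$, and let $E_i$ be one of those meeting $\Gamma_i$. Move the center of each $E_i$ along a small disc transverse to $\bar\Gamma_i$. This gives a smooth family $P_t$, $t\in\Delta$, whose Picard groups we identify. For $t\neq0$ the strict transform of $\bar\Gamma_i$ has class $\Gamma_i+E_i$.

The equations $mc_i-\sum_jN_{ij}c_j=\bar A\cdot\bar\Gamma_i$ have a positive rational solution with $c_i=O(1/m)$. Put
\[ B=\bar A+\sum_ic_i\Gamma_i,\qquad\kappa_i=2l_i-b_i\in\Z. \]
Then $B\cdot\Gamma_i=0$ and $B^2=B\cdot\bar A>0$. Also $\kappa_i=3m+O(1)$, and $K_{P_0}\cdot\Gamma_i=m+O(1)$ by adjunction. We now fix $m$ so large that Proposition~\ref{prop:model} holds, $q$ is positive definite, $P_0$ has Picard number at least $r+5$, and
\begin{equation}\label{eq:m}
\sum_ic_i<1,\qquad l_i>\sum_jN_{ij},\qquad2\kappa_i-3K_{P_0}\cdot\Gamma_i\geq2.
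\end{equation}

\begin{lem}\label{lem:B}
There are a $\Q$-divisor class $A$, ample on every $P_t$, and $\delta>0$ such that
\[ B\cdot\Gamma\geq\delta\,A\cdot\Gamma \]
for every irreducible curve $\Gamma$ on any $P_t$, other than the curves $\Gamma_i\subset P_0$.

If $G$ ranges over a compact set of real classes with $G\cdot\Gamma_i>0$ for all $i$, then all the classes $kB+G$ are ample on $P_0$ for large $k$.
\end{lem}

\begin{proof}
Put $A=\bar A-\sum c_iE_i-\epsilon E$, where $\epsilon>0$ is rational and so small that the coefficients of all the exceptional curves have total size less than one. The multiplicity of a curve of $\bar P$ at a point is at most its $\bar A$-degree. So $A$ is ample on each $P_t$ by Nakai's criterion.

The class $B-A=\epsilon E+\sum c_i(\Gamma_i+E_i)$ is effective on each $P_t$. Its components are the exceptional curves and the strict transforms of the $\bar\Gamma_i$. On every other curve, $B\cdot\Gamma\geq A\cdot\Gamma$. The components lie in finitely many classes, and except for the $\Gamma_i\subset P_0$ the degree of $B$ on each is one of the $c_i$. This gives $\delta$.

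For the last assertion choose $\epsilon'>0$ with $(G-\epsilon'A)\cdot\Gamma_i\geq0$. Once $(k\delta-\epsilon')A+G$ is ample, $kB+G-\epsilon'A$ is nef.
\end{proof}

Let $k$ be a large integer with $kB$ integral, and put
\[ K=kB+\sum_i\kappa_iE_i,\qquad H=K-K_{P_0}. \]
Then $K\cdot\Gamma_i=\kappa_i$, and $K$ is ample on $P_0$. By (\ref{eq:m}) and Lemma~\ref{lem:B}, for large $k$ the class $2H-K_{P_0}$ is ample, has square at least $5$, and has degree at least $2$ on every curve. So $|2H|$ has no base points by Reider's theorem~\cite{Rei88}, and $H^1(P_0,2H)=0$ by Kodaira vanishing.

Choose a smooth member of $|2H|$ which is transverse to the $\Gamma_i$ and avoids their intersection points. After shrinking $\Delta$ it extends to a family of smooth curves in the $P_t$. Let
\[ \pi:X_t\longrightarrow P_t \]
be the double covers branched along these curves. Then $K_{X_t}=\pi^*K$. On $X=X_0$ the curves $C_i=\pi^{-1}(\Gamma_i)$ are smooth, and they are irreducible because $H\cdot\Gamma_i>0$. Their sum has simple normal crossings.

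It remains to choose the polarization. Let $W$ be the rational combination of the $\Gamma_i$ with $W\cdot\Gamma_i=l_i-\kappa_i$. The orthogonal complement of the $\Gamma_i$ is indefinite of rank at least five. By Meyer's theorem it contains a rational class $U\neq0$ with $U^2=0$, and $B\cdot U\neq0$ by the Hodge index theorem. Put
\[ L=K+W-\frac{K\cdot W+W^2}{K\cdot U}\,U. \]
The numerator is independent of $k$, and $|K\cdot U|\to\infty$. So $L-kB$ stays bounded as $k\to\infty$. A direct computation gives
\begin{equation}\label{eq:L}
L^2=K\cdot L,\qquad L\cdot\Gamma_i=l_i,\qquad(2L-K)\cdot\Gamma_i=b_i.
\end{equation}

\begin{lem}\label{lem:ample}
For large $k$, the classes $L-\sum a_i\Gamma_i$ with $0\leq a_i\leq1$ are ample on $P_0$. After shrinking $\Delta$, the classes $K$ and $L$ are ample on all $P_t$, and $2L-K$ is ample on $P_t$ for $t\neq0$.
\end{lem}

\begin{proof}
The degree of $L-\sum a_j\Gamma_j$ on $\Gamma_i$ is at least $l_i-\sum_jN_{ij}>0$, so Lemma~\ref{lem:B} gives the first assertion. Write $2L-K=k(B-\delta A)+(k\delta A+G)$, where $G$ is bounded. The first summand is nef on $P_t$ for $t\neq0$. For large $k$ the second is ample on $P_0$, as are $K$ and $L$. Ampleness is open in $t$.
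\end{proof}

From now on $L$ and $B$ also denote the pullbacks to $X_t$, where all intersection numbers are doubled.

\subsection{Stability of the central surface}

\begin{prop}\label{prop:key}
For large $k$, every admissible path $D$ on $(X,L)$ has $\cE(D)\geq0$. If equality holds, then either $D\equiv0$, or there is $\lambda>0$ with
\[ D_s=\sum_i\Bigl(1-\frac s{\lambda\tau_i}\Bigr)_+C_i. \]
\end{prop}

\begin{proof}
In this proof $c$ denotes constants independent of $k$ and $D$. Write $D_s=\sum x_i(s)C_i+D'_s$, where $D_s'$ is effective and contains no $C_i$. Put
\[ h(s)=B\cdot D_s=B\cdot D_s'. \]
Since $B$ is nef, $h$ is convex, non-negative and compactly supported. The cycle $\pi_*D'_s$ contains no $\Gamma_i$. By Lemma~\ref{lem:B}, $h\equiv0$ only if $D'\equiv0$, and
\begin{equation}\label{eq:bounded}
|\pi^*G\cdot D_s'|\leq c\,h(s)
\end{equation}
for $G$ in any fixed bounded set of classes on $P_0$.

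Define $z_i(s)$ by requiring $D''_s=D_s'+\sum z_i(s)C_i$ to be orthogonal to every $C_j$. Then $|z_i|\leq ch$ by (\ref{eq:bounded}), and
\[ -D_s^2=2q(x-z)-(D_s'')^2. \]
Together with (\ref{eq:L}) this gives
\begin{equation}\label{eq:split}
\cE(D)=2\cF(T,x,z)+\int\Bigl[\Bigl(2L-K_X-\sum_i\chi_iC_i\Bigr)\cdot D_s'-(D_s'')^2\Bigr]ds.
\end{equation}
By (\ref{eq:bounded}), the first term under the integral is at least $(k-c)h$. Since $B\cdot D_s''=h(s)$, the Hodge index theorem gives $(D_s'')^2\leq h(s)^2/B^2$.

The convex function $h$ is an average of functions $h(0)(1-s/u)_+$. So Jensen's inequality gives $\int h^2\leq\frac23h(0)\int h$. As $L-D_0$ is nef, we have $h(0)\leq B\cdot L\leq(k+c)B^2$. Hence
\[ \int(D_s'')^2\,ds\leq\tfrac23(k+c)\int h. \]
Now (\ref{eq:split}) and Proposition~\ref{prop:model} yield
\[ \cE(D)\geq\Psi(T)+2\sum_i\|x_i-e_i-z_i\|_{L^2}^2+\Bigl(\frac k3-c\Bigr)\int h. \]
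Take $k>3c$. Then all three terms are non-negative. If they vanish, then $D'=0$, so $z=0$ and $x=e$. By Lemma~\ref{lem:Psi}, $T\in\R_{\geq0}\tau$.
\end{proof}

We fix $k$ so that this proposition and Lemma~\ref{lem:ample} hold.

\begin{proof}[Proof of Theorem~\ref{thmint:surface}]
\emph{K-stability.} Consider a non-trivial flag ideal with path $D$. If $D\equiv0$, then $\bM\geq2\bJ>0$ by Proposition~\ref{prop:reduction}. Otherwise $\bM\geq2\cE(D)\geq0$. If $\cE(D)=0$, then by Proposition~\ref{prop:key} the initial slopes of $x_{C_2}$ and $x_{C_1}$ have ratio $\tau_1/\tau_2=\sqrt[3]2$. This is impossible because these slopes are rational. So $\bM>0$.

\emph{Real polarizations.} After passing to a common model and adding a multiple of the central fiber, a real polarization has the form $\cL=L-\sum a_\nu\cD_\nu$. Here $a_\nu>0$, $\sum a_\nu=1$, and each $L-\cD_\nu$ comes from a flag ideal, with functions $x_\Gamma^\nu$. Define $x_\Gamma$ by taking as its epigraph the Minkowski combination, with coefficients $a_\nu$, of the epigraphs of the $x_\Gamma^\nu$.

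For rational $a_\nu$ this gives the path of $\cL$, since Newton polygons add under products of ideals. By continuity in $a$, the path is admissible and Proposition~\ref{prop:reduction} holds for real $a_\nu$ as well. Every slope of $x_\Gamma$ is a slope of some $x_\Gamma^\nu$, so it is still rational. Finally, if $\cD_\nu\neq0$ and $a\in(0,a_\nu]$ is rational, then $\cL^3\leq(L-a\cD_\nu)^3<0$. Indeed both classes are relatively nef, and they differ by an effective vertical divisor. So $\bJ>0$ unless $\cL=L$, and the previous argument applies.

\emph{Failure of uniform stability.} For $T\in\Q_{>0}^r$, Lemma~\ref{lem:ample} allows us to apply Lemma~\ref{lem:equality}. We get test configurations with
\[ \bM=4\cF(T,e,0)=4\Psi(T),\qquad\bJ\geq\sum_il_iT_i. \]
As $T\to\tau$, the ratio $\bM/\bJ$ tends to zero. So $(X,L)$ is not uniformly K-stable. Since $K_X$ is ample, $\Aut(X)$ is finite. By Theorem~\ref{thm:analytic}(i) there is no cscK metric in $c_1(L)$.

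\emph{The other fibers.} For $t\neq0$, Lemma~\ref{lem:ample} and Theorem~\ref{thm:analytic}(ii) give a cscK metric on $(X_t,L)$.
\end{proof}

\subsection{The Sasakian manifolds}

\begin{proof}[Proof of Theorem~\ref{thmint:main}]
Rescale $\Delta$ so that it contains $[0,1]$. Let $Z$ be a polarized elliptic curve, and put $V_t=X_t\times Z^{n-2}$. Let $\bL_t$ be a fixed integral multiple of the product polarization. The group $\Aut^0(V_t)=Z^{n-2}$ is compact and has no non-trivial connected linear subgroup. So the automorphism group of the polarized cone has identity component $\C^*$.

For $t>0$, the product of the cscK metric on $X_t$ with flat metrics is cscK. Hence $(V_t,\bL_t)$ is K-stable by Theorem~\ref{thm:analytic}(i). For $t=0$ it is K-stable by Theorem~\ref{thmint:surface} and $n-2$ applications of Theorem~\ref{thmint:product}.

Taking the product of a test configuration with an elliptic curve multiplies $\bM$ and $\bJ$ by the same positive constant. So $(V_0,\bL_0)$ is not uniformly K-stable, and by Theorem~\ref{thm:analytic}(i) it has no cscK metric.

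Lemma~\ref{lem:gray} now gives a path $\Phi_t$ on a fixed contact manifold of dimension $2n+1$ which satisfies (ii) and (iii). Lemma~\ref{lem:cone} gives the K-polystability in (i).
\end{proof}

\end{document}
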